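\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\g}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fq}{\mathfrak q}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fh}{\mathfrak h}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\Eu}{\mathcal E}
\newcommand{\Lie}{\mathcal L}
\newcommand{\U}{\mathcal U}
\newcommand{\G}{\mathcal G}
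\newcommand{\toto}{\rightrightarrows}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\grad}{\operatorname{grad}}

\begin{document}

\title[Smooth linearization]{Smooth linearization of Poisson structures and symplectic groupoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve Weinstein's smooth linearization problem for Poisson structures with reductive linear part. Such a linear part determines the germ of the Poisson structure exactly when it is compact semisimple, or the sum of a compact semisimple Lie algebra and one Lorentz algebra $\so(2n+1,1)$. For these isotropy algebras, every multiplicative symplectic form is modelled near a fixed point on the cotangent bundle of a Lie group.
\end{abstract}

\maketitle

\section{Introduction}

Geometric structures on Lie groupoids are governed by infinitesimal data. For multiplicative tensors of arbitrary type this is a theorem of Bursztyn and Drummond \cite{BD}, which unifies many earlier correspondences (e.g. \cite{BC,MX}). It moves the problem of classifying such structures to the infinitesimal level, where the first question is whether they have normal forms near singular points.

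The basic case is that of a symplectic groupoid \cite{W3}, whose infinitesimal counterpart is a Poisson structure $\pi$ on the space of units. At a zero of $\pi$, the cotangent space is a Lie algebra $\g$. The first-order model for the groupoid is $T^*G\toto\g^*$, and that for $\pi$ is the linear Poisson structure $\pi_\g$ on $\g^*$. One says that $\g$ is (smoothly) \emph{nondegenerate} if every $C^\infty$ Poisson structure with a zero at which its linear part is $\pi_\g$ is isomorphic, as a germ at that point, to the germ of $\pi_\g$ at $0$. Weinstein \cite{W1} asked in 1983 which Lie algebras have this property.

The question has been studied above all for semisimple Lie algebras. For these, linearization always holds in the formal category \cite{W1} and in the analytic category \cite{C1}. In the smooth category the answer depends on the real form. Compact semisimple Lie algebras are nondegenerate by a theorem of Conn \cite{C2}, later reproved with symplectic groupoids by Crainic and Fernandes \cite{CF}. Those of real rank at least two are degenerate \cite{W2}, and so are $\mathfrak{sl}_2(\R)$ \cite{W1} and $\su(n,1)$, see \cite[Sec.~4.3]{DZ}. Among simple Lie algebras, this leaves
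\begin{equation}\label{eq:open}
\so(m,1)\ \ (m\geq 3),\qquad \mathfrak{sp}(m,1)\ \ (m\geq 2),\qquad \mathfrak f_{4(-20)},
\end{equation}
which were expected to be nondegenerate (cf. \cite[Sec.~4.3]{DZ}). M\u{a}rcu\c{t} and Zeiser \cite{MZe} confirmed this for $\so(3,1)$, by computing its Poisson cohomology and developing a Nash--Moser method for flat functions. To our knowledge, the other cases have remained open.

In this paper we decide all of them, also in the presence of compact factors and of a center. The expectation turns out to be correct for $\so(m,1)$ with $m$ odd, and false for every other algebra in \eqref{eq:open}.

\medskip

\noindent{\bf Main results.}
We allow compact semisimple Lie algebras to be zero, and we note that $\so(1,1)=\R$.

\begin{theorem}\label{thm:intro}
A real reductive Lie algebra is smoothly nondegenerate if and only if it is isomorphic to
$$
\fc\qquad\text{or}\qquad \fc\oplus\so(2n+1,1),\quad n\geq 0,
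$$
where $\fc$ is compact semisimple.
\end{theorem}

The Lie theory of multiplicative tensors turns this into a normal form for symplectic groupoids.

\begin{corollary}\label{cor:intro}
Let $(\G,\omega)\toto M$ be a symplectic groupoid, and let $x\in M$ be a zero of the induced Poisson structure whose isotropy algebra $\g$ is listed in Theorem~\ref{thm:intro}. Let $G$ be the 1-connected Lie group of $\g$. Then there are a ball $D\subset\g^*$ centered at $0$ and a groupoid morphism $F:T^*G|_D\to\G$, covering an open embedding $(D,0)\to(M,x)$, such that $F^*\omega=\omega_{can}$.
\end{corollary}

The positive half of Theorem~\ref{thm:intro} is stated in a more precise form, with parameters, in Section~\ref{sec:adapted}, and it is proven in Section~\ref{sec:proof}. We start from the smooth Levi decomposition of Monnier and Zung \cite{MZ}, which linearizes the brackets with a maximal compact subalgebra. Their theorem already contains the cases $\fc$ and $\fc\oplus\R$, and it is the only input that relies on a fast convergence method. We then solve a single \emph{linear} equation, $\Lie_E\pi=-\pi$, for the given \emph{nonlinear} structure $\pi$. This is done first near the cone $S$ of normal elements of $\g$, by induction on their centralizers, and then everywhere else, by a flow along the symplectic leaves. What singles out the algebras $\fc\oplus\so(2n+1,1)$ is that these centralizers have the same shape, and in particular have no factor $\mathfrak{sl}_2(\R)$.

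Several ingredients have precedents. The reduction of linearization to a cohomological equation is used in \cite{CF}, and its formulation through Euler-like vector fields follows \cite{BLM,Me}. The separation into a formal and a flat problem, and the retraction onto normal matrices, appear in \cite{MZe} for the linear structure of $\so(3,1)$. Our flow is a perturbation of the gradient flow of \cite{Ne}, and the integration of flat terms along a contraction goes back to Sternberg \cite{St}.

In Section~\ref{sec:degenerate} we prove the negative half. The new examples come from singular coadjoint orbits whose centralizers do have a factor $\mathfrak{sl}_2(\R)$. The symplectic areas of spheres in such an orbit satisfy a rational relation, which a flat perturbation can destroy. Section~\ref{sec:groupoids} returns to symplectic groupoids.

\tableofcontents

\section{Preliminaries}\label{sec:prelim}

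We fix our conventions and recall the results on transversals that we need. General references are \cite{CFM,DZ} for Poisson geometry and \cite{Kn} for real Lie algebras.

\subsection{Cotangent Lie algebroids}

Let $(M,\pi)$ be a Poisson manifold. We write $\pi^\sharp\beta=\pi(\beta,\cdot)$ and $X_f=\pi^\sharp df$. The bundle $T^*M$ is a Lie algebroid with anchor $\pi^\sharp$, and its bracket satisfies $[df,\alpha]=\Lie_{X_f}\alpha$. Its cochains are the multivector fields, with differential $d_\pi$. The cocycles of degree $0$ are the Casimir functions, and
$$
d_\pi\pi=0,\qquad d_\pi E=-\Lie_E\pi\quad\text{for } E\in\mathfrak X(M).
$$
We call $E$ a \emph{Liouville field} if $d_\pi E=\pi$. The Euler vector field $\Eu$ of $\g^*$ is a Liouville field for $\pi_\g$.

\begin{remark}
In the language of \cite{BC,BD}, $E$ is a Liouville field exactly when $(-E,\id)$ is an IM $1$-form on $T^*M$. Its differential is then the canonical IM $2$-form $(\id,0)$. So Liouville fields correspond to multiplicative primitives of the symplectic form on a source 1-connected symplectic groupoid.
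\end{remark}

A section $\alpha$ of a Lie algebroid $A$, with anchor $\rho$ and differential $d_A$, generates a local flow $\Phi_t$ of automorphisms of $A$, covering the flow $\phi_t$ of $\rho(\alpha)$. It preserves every section that commutes with $\alpha$. For a cocycle $c$,
\begin{equation}\label{eq:cartan}
\frac{d}{dt}\Phi_t^*c=d_A\,\Phi_t^*(i_\alpha c).
\end{equation}

\subsection{Transversals}\label{sec:transv}

Let $Y$ be a submanifold of the base of $A$ which is transverse to the anchor. Then $A_Y=\rho^{-1}(TY)$ is a Lie subalgebroid. A vector field is \emph{Euler-like} along $Y$ if it vanishes on $Y$ and its linearization induces the identity on the normal bundle. Near $Y$, such a field is the Euler field of a tubular neighborhood \cite{BLM}.

\begin{lemma}\label{lem:BLM}
Suppose that $\alpha\in\Gamma(A)$ vanishes on $Y$ and that $\rho(\alpha)$ is Euler-like along $Y$. Over a neighborhood of $Y$, the family $\Psi_\tau=\Phi_{\log\tau}$, $0<\tau\leq1$, extends smoothly to $\tau=0$, and $\Psi_0$ is a Lie-algebroid retraction onto $A_Y$. For every cocycle $c$,
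\begin{equation}\label{eq:homotopy}
c-\Psi_0^*c=d_A\int_0^1\Psi_\tau^*(i_\alpha c)\,\frac{d\tau}{\tau}.
\end{equation}
\end{lemma}

\begin{proof}
The first assertion is the splitting theorem for Lie algebroids of Bursztyn, Lima and Meinrenken \cite[Secs.~3 and 4]{BLM}. The reason is that $\rho$ is transverse to $TY$ and relates the generator of $\Phi_t$ to the tangent lift of $\rho(\alpha)$, so this generator is Euler-like along $A_Y$. Since $\alpha|_Y=0$, we have $\Psi_0^*(i_\alpha c)=0$, so the integrand in \eqref{eq:homotopy} is smooth up to $\tau=0$. The formula now follows from \eqref{eq:cartan}.
\end{proof}

A submanifold $T$ of $(M,\pi)$ is a \emph{Poisson transversal} if $\pi^\sharp$ induces an isomorphism from its conormal bundle to its normal bundle. In this case $T$ inherits a Poisson structure $\pi_T$, and restriction of covectors identifies $A_T\subset T^*M$ with the Lie algebroid $T^*T$ of $\pi_T$. Restricting cochains to $A_T$ gives a chain map
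$$
\res:(\mathfrak X^\bullet(M),d_\pi)\to(\mathfrak X^\bullet(T),d_{\pi_T}).
$$
It sends $\pi$ to $\pi_T$, and it is the usual restriction on vector fields tangent to $T$.

\subsection{Reductive Lie algebras}

Let $\g=\fk\oplus\fp$ be a reductive Lie algebra with a Cartan decomposition. We fix an inner product $\langle\cdot,\cdot\rangle$ for which $\fk\perp\fp$, and $\ad\xi$ is skew-symmetric for $\xi\in\fk$ and symmetric for $\xi\in\fp$. Changing its sign on $\fk$ gives an invariant form, which we use to identify $\g^*$ with $\g$. An element $\xi\in\g$ is viewed both as a linear function and as a constant $1$-form on $\g^*$. Then
$$
\pi_\g^\sharp(\xi)|_x=[x,\xi].
$$
Define a quadratic map $J:\g^*\to\fp$ by $\langle J(x),\xi\rangle=\langle[x,\xi],x\rangle$ for $\xi\in\fp$. If $x=k+p$, with $k\in\fk$ and $p\in\fp$, then $J(x)=-2[k,p]$. The cone of \emph{normal elements} is
$$
S=J^{-1}(0).
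$$
The function $\nu(x)=|J(x)|^2/|x|^4$ on $\g^*\setminus\{0\}$ is homogeneous of degree $0$, and the sets $\{\nu<\delta\}$ form a basis of conical neighborhoods of $S\setminus\{0\}$.

\section{Adapted Poisson structures}\label{sec:adapted}

In this section we introduce the class of Poisson structures on which our induction runs, and we state the two results behind Theorem~\ref{thm:intro}.

\subsection{Lorentzian pairs}

\begin{definition}
A \emph{Lorentzian pair} $(\g,K)$ is given by
$$
\g=\fc\oplus\so(2n+1,1),\qquad K=C\times SO(2n+1),
$$
where $n\geq0$ and $C$ is any compact connected Lie group, with Lie algebra $\fc$. We use the Cartan decomposition in which $\fk$ is the Lie algebra of $K$ and $\fp=\R^{2n+1}$.
\end{definition}

Note that $\fc$ is now allowed to have a center.

\begin{lemma}\label{lem:pairs}
Let $(\g,K)$ be a Lorentzian pair.
\begin{itemize}
\item[(a)] For $s\in S$, the centralizers $(\g_s,K_s)$ form a Lorentzian pair, with $\g_s=\fk_s\oplus\fp_s$. The orthogonal complement of $\g_s$ is $\fq=[s,\g]$, both for the inner product and for the invariant form.
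\item[(b)] There is a map $q:\g^*\to\R^N$, whose components are polynomial Casimirs of $\pi_\g$, such that, for each $s\in S$, the sets
$$
N_\epsilon(s)=\{x:\ |J(x)|\leq\epsilon,\ |q(x)-q(s)|\leq3\epsilon\},\qquad\epsilon>0,
$$
form a basis of compact neighborhoods of the orbit $K\cdot s$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Write $s=k+p$. The operators $\ad k$ and $\ad p$ commute, so $\ad s$ is normal. Its kernel is thus $\ker\ad k\cap\ker\ad p$, which is stable under the Cartan involution, and its image is the orthogonal complement of its kernel.

Suppose that $p=0$, and write $k=(k',k'')$ with $k''\in\so(2n+1)$. The kernel of $k''$ on $\R^{2n+1}$ has odd dimension $2j+1$. Hence $K_s=C'\times SO(2j+1)$ and $\g_s=\fc'\oplus\so(2j+1,1)$, where $C'$ is the product of the connected group $C_{k'}$ and of unitary groups. If $p\neq0$, its stabilizer in $K$ is $C\times SO(2n)$, and $K_s$ is the centralizer of $k$ in this compact connected group. So $K_s$ is connected, and $\g_s=\fk_s\oplus\R p$. This is a Lorentzian pair with Lorentz factor $\so(1,1)$.

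(b) On $\fc$, take homogeneous generators of the invariant polynomials. They separate orbits, since $C$ is compact. On $\so(2n+1,1)$, take the Pfaffian and the nonconstant coefficients of the characteristic polynomial in the defining representation.

An element of $S\cap\so(2n+1,1)$ is $K$-conjugate to the sum of infinitesimal rotations, with angles $\theta_1,\dots,\theta_n$, in the standard $2$-planes of $\R^{2n}$, and of $te_{2n+1}\in\fp$. Its characteristic polynomial is $(z^2-t^2)\prod_i(z^2+\theta_i^2)$, and its Pfaffian is a fixed nonzero multiple of $t\prod_i\theta_i$. These determine $(\theta,t)$ up to permutations of the $\theta_i$ and an even number of sign changes, all of which are realized by $K$. Therefore
$$
S\cap q^{-1}(q(s))=K\cdot s,\qquad s\in S.
$$
In particular, the origin is the only zero of $(J,q)$. As the components of this map are homogeneous of positive degree, it is proper, and (b) follows.
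\end{proof}

\subsection{Definition and examples}

Let $(\g,K)$ be a Lorentzian pair. All open subsets of $\g^*$ in this section and the next are $K$-invariant.

\begin{definition}
A Poisson structure $\pi$ on an open subset of $\g^*$ is \emph{adapted} if $\pi^\sharp\xi=\pi_\g^\sharp\xi$ for all $\xi\in\fk$. A multivector field $w$ is \emph{basic} if it is $K$-invariant and $i_\xi w=0$ for all $\xi\in\fk$.
\end{definition}

Basic multivector fields are the same as $K$-equivariant maps with values in $\wedge^\bullet\fp$. If $\pi$ is adapted, then the linear action of the connected group $K$ is Hamiltonian. This has the following consequences.
\begin{enumerate}
\item The bivector field $\pi-\pi_\g$ is basic, all Casimirs are $K$-invariant, and $d_\pi$ preserves basic multivector fields.
\item A $K$-invariant $1$-form $\alpha$ commutes with every $\xi\in\fk$. So $i_\alpha$, and the pullback by the flow $\Phi_t$ of $\alpha$, preserve basic multivector fields.
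\end{enumerate}
We measure the failure of $\Eu$ to be a Liouville field by the cocycle
$$
c_\pi=\pi-d_\pi\Eu.
$$
Regarding $w=\pi-\pi_\g$ as a vector-valued function, we have
\begin{equation}\label{eq:c}
c_\pi(x)=Dw(x)\,x-w(x).
\end{equation}
In particular, $c_\pi$ is basic.

\begin{example}\label{ex:n0}
If $n=0$, then $\wedge^2\fp=0$, and $\pi_\g$ is the only adapted Poisson structure.
\end{example}

The main source of adapted structures is the following theorem.

\begin{theorem}[Monnier--Zung {\cite[Thm.~1.1]{MZ}}]\label{thm:MZ}
Let $\pi$ be a smooth Poisson structure near $0\in\g^*$, vanishing at $0$ and with linear part $\pi_\g$, where $\g$ is any real Lie algebra. Let $\fk\subset\g$ be a maximal compact semisimple subalgebra. Then, after a smooth local change of coordinates tangent to the identity, $\{\xi,\eta\}=[\xi,\eta]$ for all $\xi\in\fk$ and $\eta\in\g$.
\end{theorem}

\subsection{The main results: statements and first examples}

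The induction requires parameters. Let $\Lambda$ be a neighborhood of $0$ in $\R^d$, $d\geq0$, and let $Z\subset\Lambda$ be a closed subset, possibly empty. A \emph{family} of functions, tensor fields or maps is one that depends smoothly on $(\lambda,x)$, with $\lambda\in\Lambda$. It is
\begin{itemize}
\item \emph{$Z$-flat} if it vanishes to infinite order at all points $(\lambda,x)$ with $\lambda\in Z$;
\item \emph{flat at the origin} if it vanishes to infinite order at all points $(\lambda,0)$;
\item \emph{negligible} if it has both properties.
\end{itemize}
Composition with families of maps, and integration over an auxiliary variable, preserve $Z$-flatness. We shrink $\Lambda$ and the domain of $x$ whenever needed, so estimates may be assumed to be uniform in $\lambda$.

A family $\varphi$ of open embeddings of a ball around $0$ into $\g^*$ is \emph{admissible} if each $\varphi_\lambda$ is $K$-equivariant, fixes $0$ and preserves the functions $\xi\in\fk$, and if $\varphi-\id$ is $Z$-flat. Pullback by an admissible family preserves adaptedness, and it preserves the $Z$-flatness of $\pi-\pi_\g$.

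\begin{theorem}\label{thm:main}
Let $(\g,K)$ be a Lorentzian pair, and let $\pi$ be a family of adapted Poisson structures near $0\in\g^*$. Suppose that $\pi-\pi_\g$ is $Z$-flat, and that $\pi_\lambda-\pi_\g=O(|x|^2)$ for $\lambda=0$. Then $\varphi^*\pi=\pi_\g$ for some admissible family $\varphi$ defined near $(\lambda,x)=(0,0)$.
\end{theorem}

In the opposite direction, we prove:

\begin{theorem}\label{thm:periods}
Let $\g=\fk\oplus\fp$ be a noncompact semisimple Lie algebra. If $\fk$ is semisimple and has the same rank as $\g$, then $\g$ is degenerate. Moreover, there is a non-linearizable Poisson structure on a ball in $\g^*$ which has the same Taylor series at $0$ and the same partition into leaves as $\pi_\g$.
\end{theorem}

\begin{example}
Let $s\in\so(4,1)$ be an infinitesimal rotation in a single spacelike $2$-plane. Its orbit is the space of oriented spacelike $2$-planes, which retracts onto $S^2\times S^2$. For the linear Poisson structure, the two spheres have the same symplectic area, up to sign. For the structure of Theorem~\ref{thm:periods}, the ratio of their areas is irrational on a sequence of such leaves approaching the origin.
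\end{example}

\section{Proof of the linearization theorem}\label{sec:proof}

We prove Theorem~\ref{thm:main} by induction on $\dim\g$, for all $\Lambda$ and $Z$ at once. The case $n=0$ is Example~\ref{ex:n0}, so let $n\geq1$. If $\fc$ has a nonzero center $\mathfrak z$, then the elements of $\mathfrak z$ are Casimirs of $\pi$. We may then view $\pi$ as a family of adapted structures on $[\g,\g]^*$, with parameters in $\Lambda\times\mathfrak z^*$, and apply the inductive hypothesis with the closed set $Z\times\mathfrak z^*$. Hence we assume throughout this section that
\begin{quote}
$\g$ is semisimple, $n\geq1$, and Theorem~\ref{thm:main} holds for all Lorentzian pairs of smaller dimension.
\end{quote}

Our aim is to write $c_\pi=d_\pi b$, so that $\Eu+b$ is a Liouville field. We do this to infinite order at the origin in Section~\ref{sec:formal}, near each nonzero $K$-orbit in $S$ in Section~\ref{sec:orbit}, on a conical neighborhood of $S$ in Section~\ref{sec:cone}, and on a full neighborhood of the origin in Section~\ref{sec:flow}.

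\subsection{Formal linearization}\label{sec:formal}

We begin with the linearization of Euler-like vector fields \cite{BLM,Me}, in the form that we need.

\begin{lemma}\label{lem:euler}
Let $b$ be a $Z$-flat family of basic vector fields with $b=O(|x|^2)$. There is an admissible family $\varphi$, tangent to the identity at $0$, with $\varphi^*(\Eu+b)=\Eu$.
\end{lemma}

\begin{proof}
The vector fields $b_t(x)=t^{-2}b(tx)$ are smooth in $t\in[0,1]$, basic, $Z$-flat and $O(|x|^2)$. Their flow $\varphi_t$ is therefore defined near $0$, admissible, and tangent to the identity. Since $\frac{d}{dt}(tb_t)=[\Eu,b_t]$, we have
$$
\frac d{dt}\varphi_t^*(\Eu+tb_t)=\varphi_t^*\big([b_t,\Eu]+[\Eu,b_t]\big)=0.
$$
So we can take $\varphi=\varphi_1$.
\end{proof}

\begin{proposition}\label{prop:formal}
In the situation of Theorem~\ref{thm:main}, there is an admissible family $\varphi$ such that $\varphi^*\pi-\pi_\g$ is negligible.
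\end{proposition}

\begin{proof}
The $K$-module $\wedge^2\fp\cong\so(2n+1)$ is nontrivial and absolutely irreducible. In particular,
\begin{equation}\label{eq:noinv}
(\wedge^2\fp)^K=0,
\end{equation}
so every $\pi_\lambda$ vanishes at $0$. Its linear part differs from $\pi_\g$ only in the bracket $\wedge^2\fp\to\g$, which is $K$-equivariant. If $n\geq2$, this bracket is $u(\lambda)$ times that of $\g$, and we multiply the coordinates in $\fp$ by $u^{-1/2}$. If $n=1$, then in standard bases $k_i$ of $\so(3)$ and $p_i$ of $\fp$ it reads
$$
[p_i,p_j]=\textstyle\sum_l\epsilon_{ijl}\big(-u(\lambda)k_l+2v(\lambda)p_l\big),
$$
and we replace the coordinates $p_i$ by $(u-v^2)^{-1/2}(p_i-vk_i)$. The functions $u-1$ and $v$ are $Z$-flat and vanish at $\lambda=0$, so these changes are admissible. After them, $\pi=\pi_\g+O(|x|^2)$ and $c_\pi=O(|x|^2)$ for all $\lambda$.

The basic multivector fields whose coefficients are homogeneous polynomials of degree $j$ form, with the differential $d_{\pi_\g}$, the relative Chevalley--Eilenberg complex $C^\bullet(\g,\fk;S^j\g)$. As $\g$ is semisimple, the nontrivial irreducible summands of $S^j\g$ have no relative cohomology \cite{CE}. By \eqref{eq:noinv}, the trivial summands have no cochains in degree $2$. Hence there is a linear map $h_j$ that assigns a basic primitive to each $2$-cocycle of this complex.

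Suppose that $b_2,\dots,b_{j-1}$ are $Z$-flat and basic, and that $c_\pi-d_\pi(b_2+\dots+b_{j-1})$ is $O(|x|^j)$. Its Taylor term of degree $j$ in $x$ is a $Z$-flat family of basic $d_{\pi_\g}$-cocycles. Applying $h_j$ to it gives $b_j$, and the recursion continues. As in Borel's lemma, we set $b=\sum_j\chi(|x|/\epsilon_j)b_j$, with a cutoff function $\chi$ and with $\epsilon_j$ so small that the series converges in $C^\infty$. Then $b$ is $Z$-flat and basic, and $\pi-d_\pi(\Eu+b)$ is flat at the origin.

Let $\varphi$ be given by Lemma~\ref{lem:euler}. Then $c_{\varphi^*\pi}$ is flat at the origin. By \eqref{eq:c}, its Taylor term of degree $j$ is $j-1$ times that of $\varphi^*\pi-\pi_\g$. Since $\varphi^*\pi-\pi_\g=O(|x|^2)$, the result follows.
\end{proof}

\subsection{Primitives near a normal element}\label{sec:orbit}

The inductive hypothesis enters through the next result. Recall the map $q$ of Lemma~\ref{lem:pairs}.

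\begin{proposition}\label{prop:orbit}
Let $s\in S\setminus\{0\}$, and let $\pi$ be a family of adapted Poisson structures near $K\cdot s$. Suppose that $0\in Z$ and that $\pi-\pi_\g$ is $Z$-flat. Then, on a neighborhood of $K\cdot s$ and for $\lambda$ near $0$, there exist
\begin{itemize}
\item[(a)] a $Z$-flat family $b$ of basic vector fields with $d_\pi b=c_\pi$;
\item[(b)] a family $Q$ of $\R^N$-valued Casimirs of $\pi$ with $Q_0=q$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: the transversal.} Let $T$ be a small ball around $s$ in $\g_s\subset\g\cong\g^*$. Its conormal space is $\fq$. For $x\in T$, the operator $\ad x$ preserves $\g_s$ and $\fq$, and it is invertible on $\fq$. So $T$ is a Poisson transversal for $\pi_\g$, with $A_T=T\times\g_s$ and induced structure $\pi_{\g_s}$.

Since $0\in Z$, we have $\pi_0=\pi_\g$. Hence $T$ is a Poisson transversal for $\pi_\lambda$ when $\lambda$ is small, and $A_T$ is the graph of a $Z$-flat family of linear maps $\g_s\to\fq$. It follows that $\pi_T-\pi_{\g_s}$ and $\res\Eu-\Eu|_T$ are $Z$-flat. For $\xi\in\fk_s$, the vector $\pi^\sharp\xi|_x=[x,\xi]$ is tangent to $T$. So $A_T$ contains $\fk_s$, and $\pi_T$ is adapted for the pair $(\g_s,K_s)$.

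\smallskip
\emph{Step 2: the solution on $T$.} Since $\g$ is semisimple and $s\neq0$, we have $\dim\g_s<\dim\g$. Translation by $s$ preserves $\pi_{\g_s}$ and commutes with $K_s$, so we can apply the inductive hypothesis at the point $s$. We obtain a family $\psi$ of $K_s$-equivariant local diffeomorphisms of $T$, preserving the functions in $\fk_s$, such that $\psi-\id$ is $Z$-flat and $\psi^*\pi_T=\pi_{\g_s}$. In particular $\psi_0=\id$. After shrinking $T$, set
$$
b_T=\psi_*(\Eu|_T)-\res\Eu,\qquad Q_T=q\circ\psi^{-1}.
$$
Both terms of $b_T$ are $K_s$-invariant, and both send each function $\xi\in\fk_s$ to itself. So $b_T$ is a $K_s$-equivariant map $T\to\fp_s$, and it is $Z$-flat. As $\psi_*(\Eu|_T)$ is a Liouville field for $\pi_T$,
\begin{equation}\label{eq:bT}
d_{\pi_T}b_T=\pi_T-\res(d_\pi\Eu)=\res c_\pi.
\end{equation}
The components of $Q_T$ are $K_s$-invariant Casimirs of $\pi_T$.

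\smallskip
\emph{Step 3: a retraction.} Let $W$ be the orthogonal complement of $[s,\fk]$ in $\fq$. By the slice theorem, $(g,x,w)\mapsto g\cdot(x+w)$ identifies a neighborhood of the zero section in $K\times_{K_s}(T\times W)$ with a neighborhood $U$ of $K\cdot s$. Let $Y=K\cdot T\subset U$.

Since $T$ is a Poisson transversal, for $x\in T$ and $w\in W$ there is a unique $\sigma_x(w)\in\fq$ such that $\pi^\sharp_x\sigma_x(w)-w\in\g_s$. Define a family of $K$-invariant $1$-forms on $U$ by
$$
\alpha(g\cdot(x+w))=g\cdot\sigma_x(w).
$$
Then $\alpha$ vanishes on $Y$, and $\pi^\sharp\alpha$ is Euler-like along $Y$. We apply Lemma~\ref{lem:BLM} to the Lie algebroid over $\Lambda\times U$ formed by the cotangent Lie algebroids of the $\pi_\lambda$, and to the transversal $\Lambda\times Y$. The resulting maps $\Psi_\tau$ preserve $\lambda$, commute with $K$ and preserve the sections $\xi\in\fk$. Since $T_xY=\g_s+\pi^\sharp_x(\fk)$ for $x\in T$, we have
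\begin{equation}\label{eq:AY}
A_Y|_T=A_T+\fk.
\end{equation}

\smallskip
\emph{Step 4: extension.} The formula $\tilde b(g\cdot(x+w))=g\cdot b_T(x)$ defines a $Z$-flat family of basic vector fields on $U$, with $\res\tilde b=b_T$. By \eqref{eq:bT}, the basic cocycle $c=c_\pi-d_\pi\tilde b$ restricts to zero on $A_T$. By \eqref{eq:AY} and $K$-invariance, it restricts to zero on $A_Y$, so $\Psi_0^*c=0$. It follows from \eqref{eq:homotopy} that
$$
b=\tilde b+\int_0^1\Psi_\tau^*(i_\alpha c)\,\frac{d\tau}\tau
$$
satisfies $d_\pi b=c_\pi$. This family is basic and $Z$-flat because $c$ is, which proves (a).

For (b), extend $Q_T$ to a $K$-invariant map $Q_Y$ on $Y$. By \eqref{eq:AY}, its components are $0$-cocycles of $A_Y$, so $Q=\Psi_0^*Q_Y$ consists of Casimirs. For $\lambda=0$ we have $Q_Y=q|_Y$, and $q$ is constant along the flow of $\pi_\g^\sharp\alpha$. Hence $Q_0=q$.
\end{proof}

\subsection{Primitives near the cone of normal elements}\label{sec:cone}

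The operator $d_\pi$ commutes with multiplication by Casimirs. We use those of Proposition~\ref{prop:orbit}(b) to glue the local primitives, first at a fixed scale and then across scales.

\begin{proposition}\label{prop:cone}
Let $\pi$ be a family of adapted Poisson structures near $0$ such that $\pi-\pi_\g$ is negligible. Then there are $\delta>0$ and a negligible family $b$ of basic vector fields near $0$ such that $d_\pi b=c_\pi$ wherever $\nu<\delta$.
\end{proposition}

\begin{proof}
\emph{Step 1: rescaling.} For $|x|<5$ and $r\in\R$ small, set
$$
\pi_{\lambda,r}(x)=r^{-1}\pi_\lambda(rx),\qquad\pi_{\lambda,0}=\pi_\g.
$$
This is a family of adapted Poisson structures with parameters $(\lambda,r)$. Since $\pi-\pi_\g$ is negligible, $\pi_{\lambda,r}-\pi_\g$ is $Z'$-flat, where
$$
Z'=\{(\lambda,r):\ \lambda\in Z\text{ or }r=0\}.
$$
Note that $(0,0)\in Z'$. We write $c_{\lambda,r}$ for the cocycle $c_{\pi_{\lambda,r}}$. By \eqref{eq:c}, it equals $r^{-1}c_{\pi_\lambda}(rx)$.

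\smallskip
\emph{Step 2: gluing at a fixed scale.} Let $S_1=S\cap\{1\leq|x|\leq2\}$. For each $s\in S_1$, Proposition~\ref{prop:orbit} gives a $Z'$-flat basic primitive $b^s$ of $c_{\lambda,r}$ and Casimirs $Q^s$ of $\pi_{\lambda,r}$. They are defined on a neighborhood $U_s$ of $K\cdot s$, which we take inside $\{1/2<|x|<4\}$. By Lemma~\ref{lem:pairs}(b), we can choose $\epsilon_s>0$ with $N_{\epsilon_s}(s)\subset U_s$. Let $f_s\geq0$ be a smooth function on $\R^N$, positive at $q(s)$ and supported in the ball of radius $\epsilon_s$ around this point. Choose finitely many points $s$ such that the sets $\{f_s\circ q>0\}$ cover $S_1$, and let $\epsilon$ be the smallest of the corresponding $\epsilon_s$.

For small parameters, $|Q^s-q|<\epsilon_s$ on $N_{\epsilon_s}(s)$. So $f_s\circ Q^s$ vanishes at the points of $N_{\epsilon_s}(s)$ where $|q-q(s)|\geq2\epsilon_s$. Extending it by zero outside $N_{\epsilon_s}(s)$, we get a smooth Casimir $\chi^s$ on the open set $\{|J|<\epsilon\}$. On this set, $\chi=\sum_s\chi^s$ and $\beta=\sum_s\chi^sb^s$ satisfy
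\begin{equation}\label{eq:scale1}
d_{\pi_{\lambda,r}}\chi=0,\qquad d_{\pi_{\lambda,r}}\beta=\chi\,c_{\lambda,r}.
\end{equation}
Both vanish outside a compact subset of $\{1/2<|x|<4\}$. Moreover, $\beta$ is basic and $Z'$-flat, $\chi\geq0$, and $\chi_{0,0}>0$ on $S_1$.

Choose $\delta>0$ so small that the cone $\Gamma=\{\nu\leq3\delta\}$ meets $\{|x|\leq4\}$ inside $\{|J|<\epsilon\}$. Then $\chi$ and $\beta$ are smooth on $\Gamma$, if we let them be zero for $|x|\geq4$. Decreasing $\delta$ and the range of the parameters, we may also assume that $\chi$ is bounded below by a positive constant on $\Gamma\cap\{1\leq|x|\leq2\}$.

\smallskip
\emph{Step 3: gluing across scales.} For a large $j_0$, and for small $x\in\Gamma$, set
$$
\hat\chi_\lambda(x)=\sum_{j\geq j_0}\chi_{\lambda,2^{-j}}(2^jx),\qquad
\hat\beta_\lambda(x)=\sum_{j\geq j_0}2^{-j}\beta_{\lambda,2^{-j}}(2^jx).
$$
Only the terms with $1/2<2^j|x|<4$ contribute, and there are at most three of them. Rescaling \eqref{eq:scale1} gives $d_\pi\hat\chi=0$ and $d_\pi\hat\beta=\hat\chi\,c_\pi$.

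The function $\hat\chi$ is bounded below by a positive constant, because $1\leq2^j|x|\leq2$ for some $j\geq j_0$. Its derivatives of order $l$ are $O(|x|^{-l})$. Since $\beta$ is flat along $r=0$, every derivative of $\hat\beta$ is $O(|x|^m)$ for all $m$. Also, $\hat\beta$ is $Z$-flat and basic. Let $h$ be a smooth function on $\R$, equal to $1$ on $(-\infty,\delta]$ and to $0$ on $[2\delta,\infty)$. Then
$$
b=h(\nu)\,\hat\beta/\hat\chi,
$$
extended by zero, is smooth near the origin, negligible and basic. On $\{\nu<\delta\}$ it satisfies $d_\pi b=c_\pi$.
\end{proof}

\subsection{Primitives away from the cone}\label{sec:flow}

It remains to treat cocycles that vanish near $S$. The point is that the relevant dynamics away from $S$ is described by strict inequalities, which survive flat perturbations.

\begin{proposition}\label{prop:flow}
Let $\pi$ be as in Proposition~\ref{prop:cone}, and let $c$ be a negligible family of basic $2$-cocycles that vanishes on $\{\nu<\delta\}$. Then $c=d_\pi b$ near $0$, for a negligible family $b$ of basic vector fields.
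\end{proposition}

\begin{proof}
Consider the $K$-invariant $1$-form $\alpha_0=-J(x)/|x|^2$ on $\g^*\setminus\{0\}$. From the definition of $J$ we get $\grad|J|^2=4[x,J(x)]$, and therefore
$$
X_0:=\pi_\g^\sharp\alpha_0=-\tfrac14|x|^2\grad\nu-\nu\,\Eu.
$$
As $\grad\nu$ is orthogonal to $\Eu$,
\begin{equation}\label{eq:X0}
X_0(\log|x|)=-\nu,\qquad X_0(\nu)=-\tfrac14|x|^2|\grad\nu|^2.
\end{equation}
By Sard's theorem, $\nu$ has a regular value $\kappa\in(0,\delta)$. By homogeneity, $X_0(\nu)$ is bounded above by a negative constant on $\{\nu=\kappa\}$.

Let $h:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,\kappa/2]$ and to $1$ on $[\kappa,\infty)$. Set $\alpha=h(\nu)\alpha_0$ and $X=\pi^\sharp\alpha$. Then $X=h(\nu)(X_0+R)$, where $R=O(|x|^2)$. So, on a sufficiently small punctured ball, \eqref{eq:X0} gives
\begin{equation}\label{eq:ineq}
\begin{aligned}
X(\log|x|)&\leq0&&\text{everywhere},\\
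X(\log|x|)&\leq-\kappa/2&&\text{where }\nu\geq\kappa,\\
X(\nu)&<0&&\text{where }\nu=\kappa.
\end{aligned}
\end{equation}
By the first inequality, and since $|X|=O(|x|)$, the flow $\phi_t$ of $X$ is defined on the punctured ball for all $t\geq0$. By the third, no trajectory can leave $\{\nu<\kappa\}$. The second inequality then shows that
\begin{equation}\label{eq:decay}
\phi_t(x)\in\operatorname{supp}c\quad\Longrightarrow\quad|\phi_t(x)|\leq e^{-\kappa t/2}|x|.
\end{equation}

The flow of $\alpha$ on the cotangent bundle has the form $\Phi_t(x,\eta)=(\phi_t(x),P_t(x)\eta)$, for $\eta\in\g$. Here $P_t$ solves the linear equation $\dot P_t=(L\circ\phi_t)P_t$, where $L(x)\eta=(\Lie_{\pi^\sharp\eta}\alpha)(x)$.

We measure derivatives in $(\lambda,x)$ using the cylindrical metric $|dx|^2/|x|^2$ in the variable $x$. The coefficients of $\alpha$ are homogeneous of degree $0$, and $\pi$ is smooth and vanishes at $0$. So all derivatives of $\alpha$, of the vector field $X$ and of $L$ are bounded in this sense. By Gronwall's inequality, for each $l$ there is a constant $C_l$ such that $P_t$, and the derivatives of $\phi_t$ and $P_t$ up to order $l$, are $O(e^{C_lt})$. On the other hand, all derivatives of $c$ are $O(|x|^m)$ for every $m$. By the chain rule and \eqref{eq:decay}, the derivatives up to order $l$ of the coefficients of $\Phi_t^*c$ and $\Phi_t^*(i_\alpha c)$ are
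$$
O\big(e^{(C_l'-m\kappa/2)t}\,|x|^m\big)\qquad\text{for every }m,
$$
where $C_l'$ does not depend on $m$. Taking $m$ large, we see that $\Phi_t^*c\to0$ as $t\to\infty$, and that
$$
b=-\int_0^\infty\Phi_t^*(i_\alpha c)\,dt
$$
converges with all derivatives, each of which is $O(|x|^m)$ for every $m$. So $b$ extends smoothly across $x=0$ and is flat at the origin. It is basic and $Z$-flat because the integrand is. By \eqref{eq:cartan}, $d_\pi b=c$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

By Proposition~\ref{prop:formal}, we may assume that $\pi-\pi_\g$ is negligible. Then so is $c_\pi$. Let $b'$ be given by Proposition~\ref{prop:cone}, and let $b''$ be the primitive of $c_\pi-d_\pi b'$ given by Proposition~\ref{prop:flow}. Then $b=b'+b''$ is negligible and basic, and $\Eu+b$ is a Liouville field for $\pi$.

By Lemma~\ref{lem:euler}, there is an admissible family $\varphi$, tangent to the identity at $0$, such that $\Eu$ is a Liouville field for $\varphi^*\pi$. This means that the coefficients of $\varphi^*\pi$ are homogeneous of degree one. Since they are smooth at $0$, they are linear, and so $\varphi^*\pi=\pi_\g$. \qed

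\section{Non-linearizable Poisson structures}\label{sec:degenerate}

In this section $\g$ is reductive, and we include its center in $\fp$. We let $G$ be the product of the connected adjoint group of $[\g,\g]$ and of the center of $\g$, viewed as a vector group. The connected subgroup $K\subset G$ with Lie algebra $\fk$ is then compact.

We will use the following standard fact. If $w_1,w_2,\dots$ are smooth tensor fields on $\g^*$, each vanishing near $0$, then there are $\bar\epsilon_j>0$ such that, whenever $0<\epsilon_j<\bar\epsilon_j$, the series $\sum_j\epsilon_jw_j$ converges in $C^\infty$ on the unit ball. Its sum is flat at $0$.

\subsection{Periods of singular leaves}

Let $\g$ be semisimple of rank $l$. We call a coadjoint orbit \emph{singular} if its dimension is less than $\dim\g-l$. The \emph{period group} of a symplectic manifold is the subgroup of $\R$ generated by the symplectic areas of maps from $S^2$.

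\begin{lemma}\label{lem:periods}
The period group of a singular coadjoint orbit has rank less than $l$.
\end{lemma}

\begin{proof}
Consider the orbit $G/G_x$. Up to sign, the pullback of its symplectic form to $G$ is $d\theta_x$, where $\theta_x$ is the left-invariant $1$-form defined by $x$. A sphere in the orbit lifts to a disc in $G$ with boundary in $G_x$, so its area is the integral of $\theta_x$ over a loop in $G_x$. The form $\theta_x$ is closed on $G_x$, and the loop can be deformed into a maximal compact torus $T_x\subset G_x$. So the periods lie in $x(\Gamma)$, where $\Gamma$ is the kernel of the exponential map of $T_x$.

The lattice $\Gamma$ has rank at most $l$. If its rank is $l$, then the Lie algebra of $T_x$ is a compact Cartan subalgebra, and it contains $x$. Since $x$ is singular, it is orthogonal to a coroot $H$. As $2\pi iH\in\Gamma$, the group $x(\Gamma)$ has rank less than $l$ in this case too.
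\end{proof}

\begin{lemma}\label{lem:extension}
Let $O$ be the orbit of a semisimple element $s\neq0$, and let $\eta$ be a closed $2$-form on $O$. There is a smooth $2$-form $B$ on $\g^*$ which vanishes near $0$, is closed on every orbit, restricts to $\eta$ on $O$, and vanishes on $2^jO$ for all integers $j\neq0$.
\end{lemma}

\begin{proof}
Let $\Sigma\subset\mathbb C$ be the spectrum of $\ad s$. Choose $\epsilon>0$ such that distinct points of $\Sigma+\Sigma$ are more than $3\epsilon$ apart. Let $\U$ be the set of all $x$ such that the characteristic polynomial of $\ad x$ lies in a small open neighborhood of that of $\ad s$. We take this neighborhood so small that the eigenvalues of $\ad x$, counted with multiplicity, are within $\epsilon$ of those of $\ad s$, and that $\U$ contains neither $0$ nor $2^js$ for $j\neq0$.

Let $F$ be the locally constant function that sends a point near $\Sigma$ to the closest point of $\Sigma$. For $x\in\U$, the real operator $F(\ad x)$ depends smoothly on $x$. By the choice of $\epsilon$, we have $F(a+b)=F(a)+F(b)$ whenever $a$, $b$ and $a+b$ are eigenvalues of $\ad x$. So $F(\ad x)$ is a derivation of $\g$, and it equals $\ad\sigma(x)$ for a smooth map $\sigma:\U\to\g$.

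The map $\sigma$ is the identity on $O$. Its values are semisimple elements with a fixed characteristic polynomial, and these form finitely many closed orbits. Hence $\sigma^{-1}(O)$ is open and closed in $\U$. Let $\tilde\eta$ be the closed $2$-form on $\U$ which is $\sigma^*\eta$ on $\sigma^{-1}(O)$ and zero elsewhere. We take $B=f\tilde\eta$, where $f$ is a cutoff function of the characteristic polynomial, supported in $\U$, with $f(s)=1$. Since $f$ is constant on orbits, $B$ is closed on each of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:periods}]
Let $T$ be a maximal torus of $K$. Its Lie algebra $\ft$ is a Cartan subalgebra of $\g$. We have $l\geq2$, since $\fk$ is semisimple and $\g$ is not compact. Choose a noncompact root $\gamma$, and a nonzero $s\in\ft$ at which $\pm\gamma$, and no other roots, vanish. The orbit $O$ of $s$ is singular. Nevertheless $K_s=T$, because no compact root vanishes at $s$.

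By \cite{Mo}, $O$ is a vector bundle over $K\cdot s=K/T$. Since $\fk$ is semisimple,
$$
\pi_2(K/T)\cong H_2(K/T;\mathbb Z)\cong\mathbb Z^l.
$$
Choose $l$ spheres in $K\cdot s$ that represent a basis, and let $a_1,\dots,a_l$ be their symplectic areas. Choose a closed $2$-form $\eta$ on $O$ whose integrals $e_1,\dots,e_l$ over these spheres are linearly independent over $\mathbb Q$. Let $B$ be given by Lemma~\ref{lem:extension}, let $B_j$ be its pullback by $x\mapsto2^jx$, and set
$$
\hat B=\sum_{j\geq1}\epsilon_jB_j.
$$
We take the $\epsilon_j>0$ so small that $\hat B$ is smooth on the unit ball and flat at $0$. We also require that, for each $j$, the numbers
\begin{equation}\label{eq:areas}
2^{-j}a_i+\epsilon_je_i,\qquad i=1,\dots,l,
\end{equation}
be linearly independent over $\mathbb Q$. This excludes only countably many values of $\epsilon_j$.

On a small ball, let $\pi$ be the gauge transform of $\pi_\g$ by $\hat B$ (cf. \cite{SW}). That is, $\pi^\sharp=\pi_\g^\sharp(\id\pm\hat B^\flat\pi_\g^\sharp)^{-1}$, with the sign for which $\hat B$ is added to the symplectic form of each orbit. This is a smooth bivector field with the same image as $\pi_\g$. It is Poisson because $\hat B$ is closed on each orbit, and $\pi-\pi_\g$ is flat at $0$.

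Suppose that $\varphi$ is a Poisson isomorphism from a neighborhood of $0$, with the structure $\pi$, to an open subset of $(\g^*,\pi_\g)$. For large $j$, its domain contains the connected set $2^{-j}K\cdot s$. This set lies in a leaf of dimension $\dim O$, and it contains spheres with areas \eqref{eq:areas}. So $\varphi$ maps it into a singular coadjoint orbit whose period group has rank at least $l$. This contradicts Lemma~\ref{lem:periods}.
\end{proof}

\subsection{Deformations that raise the rank}\label{sec:rank}

The remaining degenerate cases follow from Weinstein's construction \cite{W2}, see also \cite[Sec.~4.3]{DZ}. We include the argument, in a form that allows for a center and for compact factors.

Let $\g=\fk\oplus\fa\oplus\fn$ be an Iwasawa decomposition, with open positive chamber $\fa_+$. In this subsection, $M$ is the centralizer of $\fa$ in $K$, and $P=MAN$. Let $\fh=\ft\oplus\fa$, where $\ft$ is a Cartan subalgebra of $\fm$.

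\begin{proposition}\label{prop:rank}
Suppose that $u,v\in\g^*$ vanish on $[\fk,\fk]\oplus\fn$ and have linearly independent restrictions to $\fh$. Then $\g$ is degenerate.
\end{proposition}

\begin{proof}
Let $\U$ be the set of all $x$ such that $\ad x$ has $2\dim\fn$ eigenvalues off the imaginary axis. This is the largest possible number, so $\U$ is defined by an open condition on the characteristic polynomial. By the Jordan decomposition, $\U$ consists of the conjugates of elements of $\fm+\fa_+$. The action map
$$
K\times_M(\fm+\fa_++\fn)\to\U
$$
is a diffeomorphism. Indeed, for $y\in\fm+\fa_++\fn$, the Lie algebra of $P$ is the sum of the generalized eigenspaces of $\ad y$ for eigenvalues with nonnegative real part, and $\ad y$ is invertible on the quotient by it. In particular, there is a $G$-equivariant map $\U\to K/M=G/P$.

The functionals $u$ and $v$ are $M$-invariant elements of $\fn^\perp=\fm+\fa+\fn$. Translation by them in the fibers over $K/M$ defines commuting vector fields $W_u$ and $W_v$ on $\U$. Over the point $kM$, we have $W_u(\xi)=u(\Ad_k^{-1}\xi)$. Up to sign, this is the value on the generating vector field of $\xi$ of the closed left-invariant $1$-form defined by $u$ on $K\times A=G/N$. Hence $\xi\mapsto W_u(\xi)$ is a Lie algebra cocycle, which says that $d_{\pi_\g}W_u=0$. The same holds for $W_v$. It follows that $\pi_\g+f\,W_u\wedge W_v$ is Poisson for every Casimir $f$.

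Let $x_0\in\ft+\fa_+$ be regular and nonzero. Let $f\geq0$ be a cutoff function of the central component of $x$ and of the characteristic polynomial of $\ad x$, supported in $\U\setminus\{0\}$, with $f(x_0)>0$. For small $\epsilon_j>0$,
$$
\pi=\pi_\g+\hat f\,W_u\wedge W_v,\qquad\hat f(x)=\sum_j\epsilon_jf(2^jx),
$$
is a $C^\infty$ limit of Poisson structures on the unit ball, and $\pi-\pi_\g$ is flat at $0$. At $2^{-j}x_0$, the conormal space of the orbit is $\fh$, and $W_u=u$, $W_v=v$. So the rank of $\pi$ at these points exceeds the maximal rank of $\pi_\g$, and $\pi$ is not linearizable.
\end{proof}

\subsection{Proof of Theorem \ref{thm:intro}}

If $\g$ is compact semisimple, it is nondegenerate by \cite{C2}, or by Theorem~\ref{thm:MZ}. Let $\g=\fc\oplus\so(2n+1,1)$, with $\fc$ compact semisimple. Then $\fk=\fc\oplus\so(2n+1)$ is a maximal compact semisimple subalgebra. By Theorem~\ref{thm:MZ}, a Poisson structure with linear part $\pi_\g$ is adapted in suitable coordinates. Theorem~\ref{thm:main}, with $d=0$ and $Z=\emptyset$, shows that it is linearizable.

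Now let $\g$ be any other reductive Lie algebra, so that $\fa\neq0$. If $\dim\fa\geq2$, then Proposition~\ref{prop:rank} applies, with $u$ and $v$ vanishing on $\fk\oplus\fn$. If $\dim\fa=1$, then $\g=\fc\oplus\g'$, where $\fc$ is compact semisimple and $\g'$ is simple of real rank one. By the classification of such algebras \cite{Kn}, there are three cases left.

\smallskip
\noindent{\bf The cases $\so(2m,1)$ and $\mathfrak{sp}(m,1)$ with $m\geq2$, and $\mathfrak f_{4(-20)}$.} The maximal compact subalgebras are $\so(2m)$, $\mathfrak{sp}(m)\oplus\mathfrak{sp}(1)$ and $\so(9)$. They are semisimple and of full rank, so Theorem~\ref{thm:periods} applies to $\g$.

\smallskip
\noindent{\bf The case $\su(m,1)$ with $m\geq2$.} The last diagonal entry defines a character of $\mathfrak s(\mathfrak u(m)\oplus\mathfrak u(1))$. It does not vanish on $\ft$, which may be taken to contain all imaginary traceless diagonal matrices whose last two entries agree. We apply Proposition~\ref{prop:rank} to this character, extended by zero on $\fc\oplus\fa\oplus\fn$, and to a nonzero functional that vanishes on $\fk\oplus\fn$.

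\smallskip
\noindent{\bf The case $\mathfrak{sl}_2(\R)$.} By \cite[Sec.~6]{W1}, there is a non-linearizable Poisson structure $\pi'$ with linear part $\pi_{\g'}$. The origin is an isolated zero of $\pi'$, so near it the isotropy algebras of $\pi'$ are $\R$ or $\mathfrak{sl}_2(\R)$. Hence, both for $\pi_\fc\times\pi'$ and for $\pi_\g$, the points near $0$ whose isotropy algebra contains a copy of $\fc$ are exactly those of $\{0\}\times\g'^*$. A linearization of $\pi_\fc\times\pi'$ would preserve this Poisson submanifold, and so it would linearize $\pi'$. \qed

\section{Symplectic groupoids}\label{sec:groupoids}

We now pass from Poisson structures back to multiplicative forms. Let $G$ be 1-connected with reductive Lie algebra $\g$, and let $D\subset\g^*$ be a ball centered at $0$.

\begin{lemma}\label{lem:ssc}
The symplectic groupoid $T^*G|_D\toto D$ is source 1-connected.
\end{lemma}

\begin{proof}
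The source fiber over $x$ is $\{g\in G:\ g\cdot x\in D\}$. In the Cartan decomposition $G=\tilde K\exp\fp$, the group $\tilde K$ is 1-connected and preserves $D$. For $\xi\in\fp$, the function $t\mapsto|\exp(t\xi)\cdot x|^2$ is convex, since $\xi$ acts by a symmetric operator. So the fiber is the product of $\tilde K$ and a star-shaped open subset of $\fp$.
\end{proof}

By Theorem~\ref{thm:intro}, it follows that a Poisson structure is always integrable, by a Hausdorff source 1-connected groupoid, on some neighborhood of a zero with isotropy algebra $\fc\oplus\so(2n+1,1)$.

\begin{proof}[Proof of Corollary \ref{cor:intro}]
Theorem~\ref{thm:intro} gives an open Poisson embedding $(D,0)\to(M,x)$, and hence a morphism from the Lie algebroid of $T^*G|_D$ to that of $\G$. By Lemma~\ref{lem:ssc} and Lie's second theorem \cite{MX}, it integrates to a morphism $F:T^*G|_D\to\G$. The multiplicative forms $F^*\omega$ and $\omega_{can}$ have the same infinitesimal components, namely those of the canonical IM $2$-form of $T^*D$. They are therefore equal, by \cite[Thm.~1.1]{BD}.
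\end{proof}

\begin{remark}
For compact isotropy, the groupoid can be linearized without reference to its symplectic form, as in \cite{CF}. For $\so(2n+1,1)$ with $n\geq1$, the multiplicative form is essential. In the notation of Section~\ref{sec:rank}, let $u\neq0$ vanish on $\fk\oplus\fn$, and set
$$
\rho(\xi)=\pi_\g^\sharp\xi+\hat f\,W_u(\xi)\,\Eu.
$$
Since $\xi\mapsto W_u(\xi)$ is a cocycle whose values are homogeneous of degree $0$, this defines an action of $\g$, of the kind constructed in \cite{CG,GS}. For small $\epsilon_j$, it is smooth near $0$ and agrees with the coadjoint action to infinite order there. Its orbits through the points $2^{-j}x_0$ have larger dimension than any coadjoint orbit. So the corresponding action Lie algebroid is not linearizable. By Theorem~\ref{thm:intro}, it is not isomorphic, near $0$, to the cotangent Lie algebroid of any Poisson structure.
\end{remark}

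\end{document}
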